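\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\widetilde}

\title{On the isomorphism problem for smooth flows on orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every measure-theoretic isomorphism between two typical smooth area-preserving surface flows with degenerate saddles is a homeomorphism. For typical flows with arbitrary saddles, an isomorphism preserves the genus and the multivalued Hamiltonian. If the saddles are non-degenerate, it also preserves their eigenvalues.
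\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}
This paper concerns the question of when two smooth area-preserving flows on closed orientable surfaces are measure-theoretically isomorphic. We treat flows without saddle connections whose set $\Sigma$ of fixed points consists of saddles, degenerate or not (see Section~\ref{s:flows}). Such a flow on $M$ is determined by the area form and by a closed $1$-form $\eta$, whose multivalued primitive $H$ is the Hamiltonian.

We impose a Diophantine condition. It holds as soon as the class of $\eta$ in $H^1(M,\Sigma;\R)$ avoids a certain set of Lebesgue measure zero, whatever the area form (Proposition~\ref{p:typical}).

\begin{theorem}\label{t:rigid}
Let $\vp$ and $\wt\vp$ be Diophantine flows all of whose saddles are degenerate. Then every measure-theoretic isomorphism between $\vp$ and $\wt\vp$ coincides almost everywhere with a homeomorphism.
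\end{theorem}

For these flows, then, the measurable and the topological classifications agree. The genus is arbitrary and the saddles may have different orders. In particular the theorem applies to the smooth mixing flows of Kochergin~\cite{Ko}. The second result has no restriction on the saddles.

\begin{theorem}\label{t:inv}
Let $\Phi$ be a measure-theoretic isomorphism between Diophantine flows $\vp$ on $M$ and $\wt\vp$ on $\wt M$.
\begin{itemize}
\item[(a)] Some homeomorphism $M\to\wt M$ pulls $[\wt\eta]$ back to $\pm[\eta]\in H^1(M;\R)$. In particular the surfaces have the same genus and the forms have the same group of periods $\Gamma\subset\R$.
\item[(b)] Almost everywhere, $\wt H\circ\Phi=\pm H+\mathrm{const}$ modulo $\Gamma$.
\item[(c)] If all saddles of $\vp$ are non-degenerate, so are those of $\wt\vp$, and the two flows have the same eigenvalues at their saddles, with multiplicities.
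\end{itemize}
\end{theorem}

In the presence of non-degenerate saddles we do not obtain a conjugacy, because the relative periods of $\eta$ are left undetermined. Example~\ref{ex} shows that in the genus one model of such flows the relative periods are not invariants.

Recall that $\vp$ is \emph{self-similar} if it is isomorphic to $\{\vp_{st}\}_{t\in\R}$ for some $s\ne\pm1$. The proofs also give the following.

\begin{corollary}\label{c:self}
No Diophantine flow is self-similar.
\end{corollary}

The model for Theorem~\ref{t:rigid} is Ratner's rigidity theorem for horocycle flows and their time changes~\cite{R1,R2}. For smooth surface flows, earlier results exhibit pairs which are not isomorphic. Ku\l{}aga~\cite{Ku}, answering a question from~\cite{FL}, constructed a flow without self-similarities in every genus at least two. Disjointness of rescalings was obtained by Kanigowski, Lema\'nczyk and Ulcigrai~\cite{KLU} for Arnol'd flows on the torus, and by Berk and Ulcigrai~\cite{BU} for rational rescalings of almost every flow with non-degenerate saddles. Fr\k{a}czek, Kanigowski and Ulcigrai~\cite{FKU} showed that almost every pair of the latter flows is spectrally disjoint, which leaves open what isomorphic pairs look like. Kanigowski~\cite{Ka} showed that the exponent of a typical Kochergin flow on the torus is an invariant.

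The closest rigidity statement known to us is that of Dong and Kanigowski~\cite{DK}. It concerns time changes of one von Neumann flow on the torus, whose vector field is singular at a point. Spectral methods cannot give Theorem~\ref{t:rigid}, since Kochergin flows with a strong singularity typically have countable Lebesgue spectrum~\cite{FFK}. The theorem also contrasts with the non-classifiability of area-preserving diffeomorphisms of the torus~\cite{FW}.

\subsection{Outline of the proof}
We regard each flow as a time change of the vertical flow on a translation surface. As in~\cite{R1}, Lusin's theorem shows that $\Phi$ sends nearby orbits to orbits which are close for most of a long time interval. The first step (Theorem~\ref{t:close}) is that such orbits must start very near each other. For degenerate saddles this is an estimate of Hamming balls in the spirit of~\cite{Ka}. For non-degenerate saddles it is harder, and we use versions of the cancellations of Ulcigrai~\cite{Ul} and of the absence of partial rigidity from~\cite{Ku}.

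It follows that $\Phi$ sends close returns to close returns. A close return defines a homology class, and by the Diophantine condition this class is determined by the approximate return time. Hence $\Phi$ induces a linear map in homology, the same at all scales. We deduce that $\Phi$ acts as a translation on a part of a transversal.

The return times of the two flows to a short transversal then nearly agree, so their singularities nearly coincide. For power singularities, analytic continuation shows that the error is polynomially small, and the Diophantine condition forces it to vanish. The two foliations are therefore the same. What remains is a cohomological equation, whose measurable solutions are continuous.

\subsection{Organization of the paper}
Section~\ref{s:def} contains the definitions, including the Diophantine condition. Section~\ref{s:rep} describes the time change. Theorem~\ref{t:close} is proved in Section~\ref{s:close}. In Section~\ref{s:typ} we show that almost every flow is Diophantine. The main results are derived in Section~\ref{s:main}.

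\section{Definitions}\label{s:def}
The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{Flows with saddles}\label{s:flows}
Let $M$ be a closed connected oriented surface with a smooth area form $\omega$ of total area one. Let $\mu$ be the corresponding measure and $\dist$ a Riemannian distance. For a smooth $\omega$-preserving flow $\vp$ with generator $V$, the form $\eta=\omega(\cdot,V)$ is closed.

A fixed point is a \emph{saddle of order} $m\ge2$ if, in some smooth chart centred at it, $\eta=dH$ for a homogeneous polynomial $H$ of degree $m$ which changes sign and has no other critical point. Examples are $\operatorname{Re}(x+iy)^m$ and the stopping points $y(x^2+y^2)^k$. By the Morse lemma, the saddles of order $2$ are the non-degenerate ones. The others are called \emph{degenerate}.

Throughout, a \emph{flow} is a flow of this kind whose set $\Sigma$ of fixed points is non-empty and consists of saddles, and which has no saddle connections. We put $\gamma=1-2/m_{\max}$, where $m_{\max}$ is the largest order of a saddle. Such a flow has no closed orbits, and each half-orbit not tending to a saddle is dense~\cite{May}. Hence, for $x_n$ in a compact subset of $M\setminus\Sigma$,
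\begin{equation}\label{e:aper}
t_n=O(1)\ \text{ and }\ \dist(\vp_{t_n}x_n,x_n)\to0\quad\Longrightarrow\quad t_n\to0 .
\end{equation}
All compact sets $K,K_0,K_1$ below are contained in $M\setminus\Sigma$.

\subsection{Translation surfaces}
A translation surface $Y=(\eta,\xi)$ on $(M,\Sigma)$ is given by the differentials $\eta$ and $\xi$ of its horizontal and vertical coordinates. We allow cone angle $2\pi$ at points of $\Sigma$ and normalize the area to one. The horizontal and vertical flows are denoted by $h_u$ and $v_s$. For $\ell>0$ put $Y_\ell=(\ell\eta,\xi/\ell)$, so that $t\mapsto Y_{e^t}$ is the Teichm\"uller flow.

For $a\in H_1(M,\Sigma;\Z)$ let $|a|$ be the infimum of the lengths of chains representing $a$. Given $\kappa\in(0,1)$, let $\Theta(Y)$ be the least $\Theta\in[1,\infty]$ such that
\begin{align}
\bigl|\#(I\cap S)-|I||S|\bigr|&\le\Theta\,(1+|S|)^{1-\kappa},\label{e:A}\\
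\min(|\eta(a)|,|\xi(a)|)&\ge\Theta^{-1}(1+|a|)^{-1/\kappa}\label{e:B}
\end{align}
for all horizontal segments $I$ with $|I|\le1$, all vertical segments $S$, and all $a\ne0$. If $\Theta(Y)<\infty$, there are no horizontal or vertical saddle connections, and infinite vertical half-orbits are equidistributed.

The \emph{middle} of a maximal cylinder with core $a$ is the set of its points at horizontal distance more than $6|\eta(a)|$ from the boundary. The cylinder is \emph{wide} if its middle has area greater than $1/2$.

\subsection{Interval exchange transformations}
The first return map $T_J$ of the vertical flow to a horizontal segment $J$ is an interval exchange transformation (IET). We call $J$ \emph{admissible} if each endpoint is joined to $\Sigma$ by a vertical segment missing the interior of $J$. In the absence of vertical saddle connections, every horizontal segment contains an admissible one. The lengths of the intervals exchanged on an admissible segment are the $\eta$-periods of a basis of $H_1(M,\Sigma;\Z)$.

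\begin{definition}
An IET $T$ is \emph{regular} if the following holds. Let $F$ be $C^2$ inside the exchanged intervals, with $|F''|\le Cd^{\alpha-2}$ for some $\alpha\in(0,1)$, where $d$ is the distance to their endpoints, and let $\int F'=0$. Then every measurable solution $r$ of $F=r\circ T-r$ agrees a.e.\ with a continuous function.
\end{definition}

\subsection{Diophantine surfaces}\label{s:dioph}
\begin{definition}\label{d:dioph}
A translation surface $X$ is \emph{Diophantine} if there are $\kappa$, $C_0$ and a compact subset $\mathcal G$ of its stratum such that:
\begin{itemize}
\item[(D1)] $\Theta(X_\ell)$ is finite and equals $\ell^{o(1)}$ as $\ell\to\infty$.
\item[(D2)] The set $\{t>0\colon X_{e^t}\in\mathcal G\}$ has a density, greater than $1/2$. Each $Y\in\mathcal G$ satisfies $\Theta(Y_{1/r})\le C_0r^{\kappa/2}$ for all $r\ge1$. If all cone angles are $4\pi$, each $Y\in\mathcal G$ has a wide cylinder.
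\item[(D3)] $T_J$ is regular for every admissible segment $J$.
\end{itemize}
\end{definition}

The definition is invariant under $X\mapsto X_\ell$ and under reflection. Fix a Diophantine $X$. We call $\ell$ a \emph{good scale} if $X_\ell\in\mathcal G$. By (D2) there are good scales
\begin{equation}\label{e:scales}
\ell_k\uparrow\infty,\qquad \ell_{k+1}=\ell_k^{1+o(1)},
\end{equation}
and they can be chosen to be good for two given Diophantine surfaces at once.

Let $|a|_\ell$ be the length of $a$ on $X_\ell$. Classes $a_\ell\in H_1(M,\Sigma;\Z)$, defined along a sequence $\ell\to\infty$, are called \emph{short} if $|a_\ell|_\ell\le\ell^{o(1)}$. The next lemma is immediate from \eqref{e:B} and (D1).

\begin{lemma}\label{l:gap}
If $a_\ell$ are short and either $\xi(a_\ell)=O(\ell^{1-c})$ or $\eta(a_\ell)=O(\ell^{-1-c})$, then $a_\ell=0$ for large $\ell$.
\end{lemma}

By \eqref{e:A} on $X_{1/\delta}$, a horizontal segment of length $\delta\le1$ and a vertical segment of length $s$ on $X$ meet
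\begin{equation}\label{e:count}
\delta s+O\bigl(\Theta(X_{1/\delta})(1+\delta s)^{1-\kappa}\bigr)\quad\text{times.}
\end{equation}

Let $x_0\notin\Sigma$, let $\ell$ be a large good scale and let $e_\pm\in[1,2]$. Let $J$ be the horizontal segment from $h_{-e_-/\ell}x_0$ to $h_{e_+/\ell}x_0$. By \eqref{e:A}, every vertical segment of length $C\ell$ meets $J$. The \emph{cut points} of $J$ are its endpoints and the points whose forward orbit reaches $\Sigma\cup\partial J$ within this length. We call $J$ \emph{balanced} if the cut points are $c/\ell$ apart and no vertical segment joins two points of $\Sigma\cup\partial J$.

\begin{lemma}\label{l:bal}
For a suitable $c$, the segment $J$ is balanced for all $(e_-,e_+)$ outside a set of measure $1/3$.
\end{lemma}
\begin{proof}
If two cut points both reach $\Sigma$, or reach the same endpoint, their difference is $\eta(a)$ with $|a|_\ell=O(1)$, and \eqref{e:B} applies. Otherwise $\ell$ times their difference is, up to sign, one of $e_-$, $e_+$, $e_-+e_+$ plus a number from a set of bounded cardinality which does not depend on $e_\pm$. The second condition excludes only a null set.
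\end{proof}

The \emph{return loop} of $x\in J$ is the vertical segment from $x$ to $T_Jx$, closed along $J$. The return loops generate $H_1(M;\Z)$ and have bounded length on $X_\ell$. Since $\mathcal G$ is compact, only finitely many such generating systems occur up to isomorphism. Therefore every class $a$ is a combination of return loops with coefficients $O(|a|_\ell)$, and the relations among them are generated by relations with bounded coefficients.

\section{Representation as a time change}\label{s:rep}
A \emph{flat model} of a flow is a translation surface $X=(\eta,\xi)$, where $\xi$ is a smooth closed form on $M\setminus\Sigma$ with $\xi(V)>0$, such that $\xi=dG$ near each saddle, with $G$ positively homogeneous of degree $m$ in the chart of Section~\ref{s:flows}.

Flat models exist by an argument of Calabi~\cite{Ca}. Near a saddle write $H=r^mA(\theta)$ in polar coordinates. The zeros of $A$ are simple, so $A=A_1\cos\vartheta$ for smooth functions with $A_1>0$ and $\vartheta'>0$. Put $G=r^mA_1\sin\vartheta$ and cut it off outside the chart. Then $dG(V)>0$ near the saddle. Each regular point lies on a closed transversal, and a thin flow annulus around it carries a closed form which is non-negative on $V$ and positive along the transversal. Add large multiples of finitely many such forms to the forms $dG$ and normalize the area.

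\begin{definition}
A flow is \emph{Diophantine} if it has a Diophantine flat model.
\end{definition}

Write $\omega=\rho\,\eta\wedge\xi$. Then $\rho\ge c$ and
\[
v_sx=\vp_{\tau(x,s)}x,\qquad \tau(x,s)=\int_0^s\rho(v_rx)\,dr .
\]
By Taylor's formula for $\omega$, near a saddle $\rho$ is a sum of terms homogeneous of degrees $-1-j/m$, $0\le j\le m-2$, in the flat coordinate $\zeta=H+iG$, and of a remainder whose $k$-th derivatives are $O(|\zeta|^{-1+1/m-k})$. The term with $j=m-2$ is positive.

Fix a compact set $K$ and a number $r_0>0$ which is small compared with the distance from $K$ to $\Sigma$. A \emph{prong} is a horizontal segment of length $2r_0$ issuing from a saddle. Let $\chi$ be a cutoff function equal to $1$ near $\Sigma$ and supported within flat distance $r_0$ of it. For a prong $\sigma$, let $f_\sigma(u)$ be the integral of $\chi\rho$ over the vertical segment of length $2r_0$ centred on $\sigma$ at distance $u$ from the saddle, and put $f_\sigma(u)=0$ for $u>r_0$. Integrating term by term gives
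\begin{equation}\label{e:f}
f_\sigma(u)=\sum_{j=1}^{m-2}p_{\sigma,j}u^{-j/m}-b_\sigma\log u+R_\sigma(u),\qquad R_\sigma^{(k)}(u)=O(u^{1/m-k}),\quad k=1,2.
\end{equation}
The \emph{leading coefficient} of $\sigma$ is $p_{\sigma,m-2}>0$ if $m\ge3$. If $m=2$, it is $b_\sigma=1/\lambda$, where $\pm\lambda$ are the eigenvalues at the saddle.

Consider a vertical segment from $x\in K$ to $v_sx\in K$. It crosses $O(1+s)$ prongs $\sigma_i$, counted with repetition. Let $d_i$ be the signed horizontal distance from the $i$-th crossing to the saddle. On the largest interval around $0$ in $(-r_0,r_0)$ which contains no $d_i$ we have $v_sh_ux=h_uv_sx$ and
\begin{equation}\label{e:g}
g(u):=\tau(h_ux,s)=g_0(u)+\sum_if_{\sigma_i}(|u-d_i|),\qquad g_0',\,g_0''=O(1+s).
\end{equation}
We call $g(u)-g(0)$ the \emph{shear} of the segment at displacement $u$.

\begin{lemma}\label{l:est}
For a Diophantine flow the following hold as $s\to\infty$.
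\begin{itemize}
\item[(a)] Uniformly, $g''\ge s^{2+\gamma-o(1)}$. If $\gamma=0$, then $g''(u)\asymp\sum_i|u-d_i|^{-2}$.
\item[(b)] For a.e.\ $x$, $\min|d_i|\ge s^{-1-o(1)}$, and $|g'(u)|\le s^{1+\gamma+o(1)}$ for $|u|\le\frac12\min|d_i|$.
\item[(c)] For a.e.\ $x$, $\tau(x,s)=s+O(s^{1-c})$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) By \eqref{e:count} and (D1), each prong is crossed within $s^{-1+o(1)}$ of its saddle. Also $f_\sigma''(u)\ge cu^{-3+2/m}-C$, and the negative terms add up to $O(s)$.

(b) The first claim follows from the Borel--Cantelli lemma along $s=2^n$. By \eqref{e:count}, an interval of length $1/s$ contains at most $s^{o(1)}$ of the $d_i$. Hence $\sum|d_i|^{-1-\gamma}\le s^{1+\gamma+o(1)}$.

(c) The function $\min(\rho,N)$ has Lipschitz norm $O(N^C)$ and is within $O(N^{-c})$ of $\rho$ in $L^1$. By \eqref{e:A} and Koksma's inequality, its integrals over vertical segments of length $s$ deviate from their mean by $O(N^Cs^{1-\kappa})$. Taking for $N$ a small power of $s$ gives $\|\tau(\cdot,s)-s\|_{L^1}=O(s^{1-c})$. Now apply the Borel--Cantelli lemma along $s=n^C$ with $C$ large, and use the monotonicity of $\tau$ in $s$.
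\end{proof}

By Egorov's theorem, (b) and (c) are uniform on compact sets of measure arbitrarily close to one.

\section{Orbits which stay close}\label{s:close}

\subsection{Main result and outline of the proof}
\begin{theorem}\label{t:close}
For a Diophantine flow there are $\theta\in(0,1)$ and a compact set $K$ of positive measure with the following property. Suppose that $x_n,y_n\in K$, $t_n\to\infty$, $\ve_n\to0$ and
\begin{equation}\label{e:hyp}
\bigl|\{t\in[0,t']\colon\dist(\vp_tx_n,\vp_ty_n)>\ve_n\}\bigr|\le\theta t'\quad\text{for all }0<t'\le t_n.
\end{equation}
Then $y_n=\vp_{r_n}h_{u_n}x_n$ with $r_n\to0$ and $|u_n|\le t_n^{-1-\gamma+o(1)}$.
\end{theorem}

Letting $t'\to0$ gives $\dist(x_n,y_n)\le\ve_n$, so only the bound on $u_n$ needs proof. Fix a compact set $K_0$ with non-empty interior and $\mu(K_0)>2/3$. We say that $y$ has \emph{offset} $u$ from $x$ if $x\in K_0$ and $y=\vp_rh_ux$ with $|r|\le1$. By \eqref{e:aper}, a sufficiently small offset is unique.

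The difficulty is that two orbits might be close through many short encounters with different offsets. For $\gamma>0$ the time spent at offsets of size $\delta$ is polynomially small in $\delta$, and we can sum over dyadic $\delta$. For $\gamma=0$ this fails. Instead we place both orbits in a wide cylinder and read off their positions from their periods of revolution.

\subsection{Technical details: the case $\gamma>0$}
For small $\ve>0$ put $W(\delta)=\delta^{-1/(1+\gamma)-\ve}$, so that $W(\delta)\le\delta^{-1+\ve}$.

\begin{lemma}\label{l:deg}
There are $c=c(\ve)>0$ and, for all small $\delta$, sets $B_\delta$ with $\mu(B_\delta)\le\delta^c$ such that the following holds. Let $x\notin B_\delta$ and let $y$ have offset $u$ from $x$, where $\delta/2<|u|\le\delta$. Then the times $t\in[0,W(\delta)]$ at which $\vp_ty$ has an offset of size at most $\delta$ from $\vp_tx$ have measure at most $\delta^cW(\delta)$.
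\end{lemma}
\begin{proof}
Put $W=W(\delta)$. An orbit of duration $W$ has length at most $CW$. Include in $B_\delta$ the points of $K_0$ whose vertical orbit of this length has $\min|d_i|\le2\delta$. They have measure $O(\delta W)$.

Let $t$ be a time as in the statement, with $\vp_tx=v_sx$ and offset $u'$. The points $h_uv_sx$ and $h_{u'}v_sx$ lie on the orbit of $y$, within length $O(W)$ of each other. If they were distinct, we would get a class $a$ with $|a|_{1/\delta}=O(1)$ and $0<|\xi(a)|=O(\delta^{-1+\ve})$, contrary to Lemma~\ref{l:gap}. So they coincide and $|g(u)-g(0)|\le2$. Hence $|g'(w)|\le4/\delta$ for some $|w|\le\delta$.

Let $E_s$ be the set of the remaining $x\in K_0\cap v_{-s}K_0$ for which such a $w$ exists. The incoming separatrices of length $s$ cut a fixed horizontal segment into $O(s)$ intervals, each of length at most $s^{-1+o(1)}$ by \eqref{e:count}. Lemma~\ref{l:est}(a) applies on each interval which meets $E_s$. Therefore
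\[
\mu(E_s)\le Cs\bigl(\delta+\delta^{-1}s^{-2-\gamma+o(1)}\bigr)\le\delta^{\ve/3}\qquad\text{for }\delta^{\ve/2}W\le s\le CW.
\]
By Fubini's theorem and Markov's inequality, $|\{s\le CW\colon x\in E_s\}|\le\delta^{\ve/6}W$ for $x$ outside a set of measure $O(\delta^{\ve/6})$, which we add to $B_\delta$. As $\rho$ is bounded on $K_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:close} for $\gamma>0$]
By the maximal ergodic theorem and the Borel--Cantelli lemma, the following holds for a.e.\ $x$ and all small dyadic $\delta$: the point $x$ is not in $B_\delta$, and its orbit spends a proportion at most $\delta^{c/2}$ of any interval $[0,t']$ in $B_\delta$. Choose $K\subset K_0$ on which this is uniform for each small $\ve=1/j$, and on which the ergodic averages of $K_0$ converge uniformly. Put $\theta=1/3$.

Let $\delta$ be dyadic with $\delta/2<|u_n|\le\delta$, and suppose that $W(\delta)\le t_n$ with $n$ large. By \eqref{e:hyp}, during at least a third of $[0,W(\delta)]$ the point $\vp_ty_n$ has an offset of size $O(\ve_n)$ from $\vp_tx_n$. By Lemma~\ref{l:deg}, offsets of size at most $\delta$ take up a proportion at most $\delta^c$.

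For dyadic $\delta'>\delta$, cover $[0,W(\delta)]$ by consecutive intervals of length $W(\delta')$. In each of them, apply Lemma~\ref{l:deg} from a time arbitrarily near the first one at which the offset has size in $(\delta'/2,\delta']$ and $\vp_tx_n\notin B_{\delta'}$. We see that such offsets take up a proportion $O(\delta'^{c/2})$. The total is $O(\ve_n^{c/2})$, a contradiction. Thus $W(\delta)>t_n$ for large $n$, and $\ve$ is arbitrary.
\end{proof}

\subsection{Technical details: the case $\gamma=0$}
Now all saddles are non-degenerate. The first lemma says that at a good scale the shear comes from the nearest saddles.

\begin{lemma}\label{l:shear}
Fix a compact set $K$ and $S\ge1$. Let $\ell$ be a good scale and $2S\le R\le r_0\ell$. For a vertical segment of length $s\le S\ell$ with ends in $K$, and for $|u|\le S/\ell$ in the domain of $g$,
\[
g(u)-g(0)=\sum_{|d_i|\le R/\ell}\bigl(f_{\sigma_i}(|u-d_i|)-f_{\sigma_i}(|d_i|)\bigr)+O\bigl(|u|(s+\ell R^{-\kappa/2})\bigr).
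\]
The sum has $O(R)$ terms. For fixed $R$ and $\ell\to\infty$ they equal $-b_{\sigma_i}\log(1-u/d_i)+o(1)$.
\end{lemma}
\begin{proof}
By \eqref{e:count} and (D2), for $1/\ell\le w\le 2r_0$ a prong $\sigma$ is crossed $ws+O((w\ell)^{1-\kappa/2})$ times within distance $w$ of its saddle. Put $w_0=R/\ell$. Integration by parts gives
\[
\sum_{\sigma_i=\sigma,\ |d_i|>w_0}f_\sigma'(|d_i|)=-sf_\sigma(w_0)+O(\ell R^{-\kappa/2}),\qquad\sum_{|d_i|>w_0}d_i^{-2}=O(\ell^2/R).
\]
Left and right prongs contribute to $g'(0)$ with opposite signs. Each saddle has two of each, with the same $b_\sigma$, so the terms $\pm sf_\sigma(w_0)$ add up to $O(s)$. The claim follows from \eqref{e:g}, Taylor's formula and \eqref{e:f}.
\end{proof}

The second lemma excludes partial rigidity. As in~\cite{Ku}, the reason is convexity.

\begin{lemma}\label{l:npr}
If $K$ is compact, $|t_n|\to\infty$ and $\ve_n\to0$, then the measure of $A_n=\{x\in K\colon\dist(\vp_{t_n}x,x)\le\ve_n\}$ tends to zero.
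\end{lemma}
\begin{proof}
Enlarging $K$, we may assume $t_n>0$. For $x\in A_n$ write $\vp_{t_n}x=v_sx$. By Lemma~\ref{l:est}(c) we may discard the points with $s<t_n/2$. Put $Q^2=\sum d_i^{-2}$ and $\delta=1/(2Q+2|g'(0)|)$. By Lemma~\ref{l:est}(a), $g''\asymp Q^2$ on $[-\delta,\delta]$. Thus, uniformly in $x$ and $n$, the function $w\mapsto g(\delta w)-g(0)$ is bounded on $[-1,1]$, and either its first or its second derivative is bounded away from zero there.

We have $\vp_{t_n}h_ux=\vp_{g(0)-g(u)}h_uv_sx$, and $h_uv_sx$ is within $O(\ve_n)$ of $h_ux$. So if $|u|\le\delta$ and $h_ux\in A_n$, then \eqref{e:aper} gives $g(u)-g(0)=o(1)$. Hence each $x$ is the centre of a horizontal interval in which $A_n$ has density $o(1)$. The Besicovitch covering lemma on horizontal segments and Fubini's theorem finish the proof.
\end{proof}

\begin{lemma}\label{l:cyl}
There is $N$ with the following property. Let $\ell\ge N$ be a good scale and suppose that
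\begin{itemize}
\item[(i)] $|\tau(x,s)-s|+|\tau(y,s)-s|\le\ell/N$ for $0\le s\le2N\ell$;
\item[(ii)] $\dist(\vp_tx,\vp_ty)\le1/N$ for all $t\in[0,N\ell]$ outside a set of measure $\ell/N$.
\end{itemize}
Then for some $t\in[0,N\ell]$ the point $\vp_ty$ has an offset of size at most $1/\ell$ from $\vp_tx$.
\end{lemma}
\begin{proof}
Otherwise there are counterexamples $\ell,x_n,y_n$ with $N=n\to\infty$. We pass to subsequences freely. Call the times excluded in (ii) \emph{exceptional}, and write $x\approx y$ if $\dist(x,y)\to0$ uniformly.

\emph{Step 1: a common cylinder.} We may assume that $X_\ell\to Y\in\mathcal G$. Identify $X_\ell$ with $Y$ by piecewise affine maps whose derivatives tend to the identity. By (i), the paths $s\mapsto\vp_{s\ell}x_n$ and $s\mapsto\vp_{s\ell}y_n$ converge to vertical paths in $Y$. Each meets $\Sigma$ at most once and is equidistributed afterwards. So at some time $s_0\ge1$ both lie in the middle of a wide cylinder $Z$, at points $x_\infty$ and $y_\infty$. Move the origin of time to $s_0\ell$.

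Let $(-w,q)$ be the period of the core of $Z$, with $q>0$. Then $w\ne0$, and $v_q=h_w$ well inside $Z$. The corresponding cylinder of $X_\ell$ has period $(-w_n,q_n)\to(-w,q)$. Put $P(x)=\tau(x,q_n\ell)$, so that $\vp_{P(x)}x=h_{w_n/\ell}x$.

\emph{Step 2: the periods of revolution agree.} Call $t\in[0,3q\ell]$ \emph{proper} if $x=\vp_tx_n$ lies in $K_0$ and neither $t$ nor $t+P(x)$ is exceptional. The map $t\mapsto t+P(\vp_tx_n)$ is increasing, and its derivative $\rho(h_{w_n/\ell}x)/\rho(x)$ tends to $1$ when $x\in K_0$. Hence only $o(\ell)$ of the time spent in $K_0$ is not proper. So for each $\epsilon>0$ and large $n$, proper times fill a fixed proportion of every subinterval of length $\epsilon\ell$.

Let $t$ be proper, $x=\vp_tx_n$ and $y=\vp_ty_n$. Inside the cylinder, $y=h_uv_sx$ with $0\le s<q_n\ell$ and $u=O(1/\ell)$. Both $P(v_sx)-P(x)$ and $P(y)-P(v_sx)$ are shears, at displacements $w_n/\ell$ and $u$. The rectangles involved stay at distance at least $c/\ell$ from the boundary of the cylinder. Lemma~\ref{l:shear} thus gives $P(x)-P(y)=O(1)$. Moreover
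\[
\vp_{P(x)}y\approx\vp_{P(x)}x\approx x\approx y\approx\vp_{P(y)}y .
\]
By \eqref{e:aper}, $P(\vp_tx_n)-P(\vp_ty_n)\to0$ uniformly over proper times.

\emph{Step 3: $x_\infty=y_\infty$.} Fix $s\in(0,3q)$ and take proper times $t_\pm=(s\pm\epsilon+o(1))\ell$. The difference $P(\vp_{t_+}x_n)-P(\vp_{t_-}x_n)$ is the shear of the segment between these two points at displacement $w_n/\ell$. Apply Lemma~\ref{l:shear} and let $n\to\infty$, then $\epsilon\to0$, then $R\to\infty$. If the horizontal line through $v_sx_\infty$ hits a saddle at signed distance $d$, the limit is $b\Lambda(d)$, where $b>0$ and
\[
\Lambda(d)=-\log(1-w/d)=\int_0^w\frac{dr}{d-r}.
\]
Otherwise the limit is zero. By Step 2, the limit for $y_\infty$ is the same.

Let $s\in(0,q]$. If $v_sx_\infty$ sees a saddle at distance $d$, then $v_sy_\infty$ sees one at some distance $d'$, and conversely. Using the heights $s$ and $s+q$, we get $b\Lambda(d)=b'\Lambda(d')$ and $b\Lambda(d-w)=b'\Lambda(d'-w)$. The first equation shows that $d$ and $d'$ have the same sign. On each of the two half-lines $|\Lambda|$ is strictly log-convex, so $\Lambda(d-w)/\Lambda(d)$ is strictly monotone. Hence $d=d'$.

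Develop $Z$ onto a strip in the plane, together with the saddles which are horizontally visible from it. We have shown that this set of saddles is invariant under translation by $y_\infty-x_\infty$. It misses the open strip and meets both boundary lines. As the translated strip overlaps the original one, the translation is parallel to the strip. It permutes the boundary saddles, of which there are finitely many modulo $(-w,q)$. So it is a rational multiple of $(-w,q)$, and also the period of a class in $H_1(M,\Sigma;\Z)$. By \eqref{e:B}, this class is a rational multiple of the core. The core is a simple closed curve, hence primitive, so the multiple is an integer. Therefore $x_\infty=y_\infty$.

\emph{Step 4: conclusion.} Move the origin of time by $o(\ell)$ to a proper time. By Step 3 and (i), $y_n=\vp_{r_n}h_{u_n}x_n$ with $u_n=o(1/\ell)$ and $r_n=o(\ell)$. Let $t\le q\ell$ be proper with $t-r_n$ not exceptional, and put $x=\vp_tx_n$. By Lemma~\ref{l:shear} the shear at displacement $u_n$ tends to zero, so
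\[
\vp_{-r_n}x\approx\vp_{t-r_n}y_n=\vp_th_{u_n}x_n\approx x .
\]
If $r_n$ is bounded, then $r_n\to0$ by \eqref{e:aper}, and $x_n,y_n$ are not a counterexample.

Suppose that $|r_n|\to\infty$. The segment between $x$ and $\vp_{-r_n}x$ has length $o(\ell)$. If $R\to\infty$ slowly, it has no $|d_i|\le R/\ell$, except for a set of $t$ of measure $O(R|r_n|)=o(\ell)$. For the other $t$, Lemma~\ref{l:shear} shows that $\vp_{-r_n}h_ux\approx h_ux$ whenever $|u|\le|w|/3\ell$. These points $h_ux$ fill a fixed proportion of an embedded rectangle in the cylinder, so their measure is bounded below. This contradicts Lemma~\ref{l:npr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:close} for $\gamma=0$]
Put $\theta=1/(2N^2)$, and let $K\subset K_0$ be a set on which Lemma~\ref{l:est}(c) is uniform. Take scales \eqref{e:scales} and a large fixed $k_0$. For each $k\ge k_0$ with $N\ell_k\le t_n$, Lemma~\ref{l:cyl} gives a time at most $N\ell_k$ at which the orbits of $x_n$ and $y_n$ have an offset $u^{(k)}$ with $|u^{(k)}|\le1/\ell_k$.

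The two orbit segments between the times for $k$ and $k+1$, together with the two offsets, form a loop. Its class is short at scale $\ell_k$, and its $\xi$-period is $O(\ell_{k+1}^{1-c})$ by Lemma~\ref{l:est}(c). If $k_0$ is large, Lemma~\ref{l:gap} shows that the class vanishes, so $u^{(k+1)}=u^{(k)}$. For large $n$, the arc joining $x_n$ to $y_n$ remains arbitrarily short up to time $N\ell_{k_0}$, and the integral of $\eta$ over it does not change. Hence $u^{(k_0)}=u_n$. The largest allowed $k$ now gives $|u_n|\le t_n^{-1+o(1)}$.
\end{proof}

\section{Almost every flow is Diophantine}\label{s:typ}

\begin{proposition}\label{p:typical}
For each $(M,\Sigma)$ there is a null set $\mathcal N\subset H^1(M,\Sigma;\R)$ such that every flow with fixed point set $\Sigma$ and $[\eta]\notin\mathcal N$ is Diophantine.
\end{proposition}

We use the following standard facts. The Teichm\"uller flow is ergodic on each component of a stratum, with respect to a probability measure in the Lebesgue class~\cite{Mas,V1}. For some $\kappa>0$ and a.e.\ IET with a given irreducible permutation, the Birkhoff sums of length $n$ of a zero mean function $\psi$ are $O(\|\psi\|_{BV}\,n^{1-\kappa})$~\cite{Zo,Fo,MMY1}. The next lemma follows the method of~\cite{MMY1}.

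\begin{lemma}\label{l:reg}
Almost every IET with a given irreducible permutation is regular.
\end{lemma}
\begin{proof}
Accelerate the Rauzy--Veech induction by inducing it on a small open set, as in~\cite{AF}. Let $I_k$ be the inducing intervals and let $F_k$ be the sum of $F$ up to the first return to $I_k$. Let $B(j,k)$ be the action of this summation, from level $j$ to level $k$, on functions which are constant on the exchanged intervals. For a.e.\ $T$ the return times grow exponentially and $\|B(k-1,k)\|=e^{o(k)}$. By the Oseledets theorem there is an equivariant splitting $E^s\oplus E^{cu}$, with angles $e^{-o(k)}$, such that
\[
\|B(j,k)|_{E^s}\|\le e^{-c(k-j)+o(k)},\qquad\|B(j,k)^{-1}|_{E^{cu}}\|\le e^{o(k)}\qquad(j\le k).
\]

For each $\epsilon>0$, the function $F'$ is within $O(\epsilon^\alpha)$ in $L^1$ of a zero mean function of variation $O(1/\epsilon)$. Hence $\int_{I_k}|F_k'|=O(e^{-ck})$. Thus $F_k=\psi_k+O(e^{-ck})$ with $\psi_k$ piecewise constant, and $\Delta_k=\psi_k-B(k-1,k)\psi_{k-1}$ decays exponentially. Put $\psi=\psi_0+\sum_{j\ge1}B(0,j)^{-1}\Delta_j^{cu}$. Then
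\[
\psi_k-B(0,k)\psi=\sum_{j\le k}B(j,k)\Delta_j^s-\sum_{j>k}B(k,j)^{-1}\Delta_j^{cu}=O(e^{-ck}).
\]
Any Birkhoff sum splits into $e^{o(k)}$ sums of each level $k$, so the Birkhoff sums of $F-\psi$ are bounded. Over an IET without connections, a function which is continuous on the closed exchanged intervals and has bounded Birkhoff sums is a coboundary with a continuous transfer function~\cite[Corollary~3.6]{MMY2}. This applies to $F-\psi$.

If $F$ is a measurable coboundary, then so is $\psi$. Veech's criterion~\cite{V2,AF} then gives $tB(0,k)\psi\to0$ modulo integer vectors for every real $t$, whence $B(0,k)\psi\to0$. The cocycle has an invariant subspace of dimension twice the genus on which it has no zero exponents~\cite{Fo}, and it acts on the quotient by finitely many invertible maps~\cite{V2}. Therefore $\psi\in E^s$. So $\psi$ also has bounded Birkhoff sums and a continuous transfer function. By ergodicity, transfer functions are unique up to a constant.
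\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:typical}]
For small $\kappa$ we have $\Theta(Y)<\infty$ for a.e.\ $Y$. Indeed, \eqref{e:A} follows from the bound on Birkhoff sums, and \eqref{e:B} from the Borel--Cantelli lemma in period coordinates. By its definition, $\log\Theta(Y_\ell)-\log\Theta(Y)$ is uniformly bounded for $1/e\le\ell\le e$. A bounded coboundary has mean zero, so the ergodic theorem gives $\log\Theta(Y_{e^t})=o(|t|)$ a.e.\ as $t\to\pm\infty$. This proves (D1), and shows that $\sup_{r\ge1}r^{-\kappa/2}\Theta(Y_{1/r})$ is a.e.\ finite.

If all cone angles are $4\pi$, the stratum is connected and contains a surface consisting of one vertical cylinder~\cite{KZ}. All nearby surfaces have a wide cylinder, so by ergodicity almost all surfaces do. We can therefore choose $\mathcal G$ of measure greater than $1/2$, and (D2) holds a.e. Condition (D3) holds a.e.\ by Lemma~\ref{l:reg}, since $H_1(M,\Sigma;\Z)$ has countably many bases.

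Cover the space of marked translation structures on $(M,\Sigma)$, of all areas, by countably many period charts. By Fubini's theorem, for $[\eta]$ outside a null set $\mathcal N$ and for a.e.\ $[\xi]$, the surface with these periods in any chart is Diophantine once $\xi$ is normalized. Now take a flow with $[\eta]\notin\mathcal N$ and any flat model of it. Adding to $\xi$ small closed forms with compact support in $M\setminus\Sigma$ makes $[\xi]$ range over an open set and gives, after normalization, other flat models. One of them is Diophantine.
\end{proof}

\section{From close orbits to rigidity of isomorphisms}\label{s:main}
Let $\Phi$ be an isomorphism between Diophantine flows $\vp$ and $\wt\vp$. Objects attached to $\wt\vp$ carry a tilde. After a change on a null set, $\Phi$ is an everywhere equivariant bijection between invariant sets of full measure. We fix scales \eqref{e:scales} which are good for both flows, and write $\ell=\ell_k$.

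\subsection{The action on a transversal}
\begin{lemma}\label{l:holder}
We have $\gamma=\wt\gamma$. There are horizontal segments $I\subset M$ and $\wt I\subset\wt M$, a compact set $E\subset I$ of positive length, and continuous maps $\pi\colon E\to\wt I$ and $r\colon E\to\R$ such that $\Phi x=\wt\vp_{r(x)}\pi x$. The map $\pi$ is injective, preserves Lebesgue measure, and satisfies $|\pi x-\pi y|\le|x-y|^{1-o(1)}$ as $|x-y|\to0$. Lemma~\ref{l:est}(c) is uniform on $E$ and on $\pi E$.
\end{lemma}
\begin{proof}
Let $\theta$ and $\wt K$ be given by Theorem~\ref{t:close} for $\wt\vp$. Let $\Phi$ be continuous on a compact set $K_1$ with $\mu(K_1)>1-\theta/2$. Choose a compact set $K\subset K_1\cap\Phi^{-1}\wt K$ of positive measure such that the ergodic averages of $K_1$ converge uniformly on $K$, and Lemma~\ref{l:est} is uniform on $K$ and on $\Phi K$.

Let $x$ and $y=h_ux$ lie in $K$, with $u\to0$, and let $t\le|u|^{-1/(1+\gamma)+\ve}$. By Lemma~\ref{l:est}(b), $\dist(\vp_tx,\vp_ty)\to0$ uniformly over those $t$ for which $\vp_tx\in K_1$. If also $\vp_ty\in K_1$, the images under $\Phi$ are close as well. This gives \eqref{e:hyp} for $\Phi x,\Phi y$ and all $t'$ larger than a constant. For smaller $t'$ it follows from the continuity of $\wt\vp$. Hence
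\[
\Phi y=\wt\vp_{o(1)}h_{\wt u}\Phi x,\qquad|\wt u|\le|u|^{(1+\wt\gamma)/(1+\gamma)-o(1)} .
\]

Take $E=K\cap I$ of positive length, with $I$ so short that $\Phi E$ lies in a small flow box around a horizontal segment $\wt I$. This defines $\pi$ and $r$, and $\pi$ is injective because $\Phi$ is. A subset $A$ of a horizontal segment sweeps out measure $t|A|$ in a short time $t$, so $\pi$ preserves Lebesgue measure. In particular $\pi$ is not H\"older with exponent greater than one, and $\wt\gamma\le\gamma$. By symmetry $\wt\gamma=\gamma$.
\end{proof}

For $x,y\in E$ we have
\begin{equation}\label{e:corr}
\vp_tx=y\quad\Longleftrightarrow\quad\wt\vp_{t+r(x)-r(y)}\pi x=\pi y .
\end{equation}
Closing these two orbit segments along $I$ and $\wt I$ gives classes $a\in H_1(M;\Z)$ and $\wt a\in H_1(\wt M;\Z)$, which we call \emph{corresponding}. By Lemma~\ref{l:est}(c), $\wt\xi(\wt a)-\xi(a)=O(1+|t|^{1-c})$.

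\subsection{The action in homology}
\begin{proposition}\label{p:L}
There is a homomorphism $L\colon H_1(M;\Z)\to H_1(\wt M;\Z)$ such that
\begin{equation}\label{e:L}
|La|_\ell\le\ell^{o(1)}|a|_\ell,\qquad|\wt\xi(La)-\xi(a)|\le\ell^{1-c}|a|_\ell
\end{equation}
for all $a$ and large $\ell=\ell_k$. Moreover $\wt\eta\circ L=\pm\eta$, and $\pi x=\pm x+\mathrm{const}$, with the same sign, on a subset of $E$ of positive length.
\end{proposition}
\begin{proof}
Let $J$ be a balanced segment at scale $\ell$ around a density point of $E$. Every interval exchanged by $T_J$ has length at least $c/\ell$, so for large $k$ it contains a point $x\in E$ with $T_Jx\in E$. Let $a_i$ be the classes of these return loops and $\wt a_i$ the corresponding classes. By Lemma~\ref{l:holder}, the $\wt a_i$ are short. By Lemma~\ref{l:gap}, every relation with bounded coefficients among the $a_i$ also holds among the $\wt a_i$. So $a_i\mapsto\wt a_i$ defines a homomorphism $L_k$, which satisfies \eqref{e:L} at scale $\ell_k$. By \eqref{e:scales}, the classes $L_{k+1}a_i-L_ka_i$ are short, with $\wt\xi$-periods $O(\ell^{1-c})$. They therefore vanish, and $L_k$ is eventually a constant $L$.

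The functional $\wt\eta\circ L$ has size at most $\ell^{-1+o(1)}$ on the $a_i$. The intersection form is non-degenerate and only finitely many systems $(a_i)$ occur. Hence $\wt\eta(La)=\sum_ic_i\,(a\cdot a_i)$ with $|c_i|\le\ell^{-1+o(1)}$. Represent a fixed class $a$ by horizontal and vertical segments. Then \eqref{e:A} gives $a\cdot a_i=\eta(a)\xi(a_i)+O(\ell^{1-\kappa})$, so
\[
\wt\eta(La)=\eta(a)\sum_ic_i\xi(a_i)+o(1).
\]
Letting $k\to\infty$, we get $\wt\eta\circ L=\nu\eta$ for some $\nu\in\R$.

Let $x\ne y$ be density points of $E$. By \eqref{e:A}, the first hit map from $[x-1/\ell,x+1/\ell]$ to $[y-1/\ell,y+1/\ell]$ is a boundedly-to-one piecewise translation, along segments of length $O(\ell)$. For large $k$ it therefore sends some $x_k\in E$ to some $y_k\in E$. Let $a^{(k)}$ and $\wt a^{(k)}$ be the corresponding classes of this orbit segment.

The difference $a^{(k+1)}-a^{(k)}$ is represented by two orbit segments and the horizontal segments $[x_k,x_{k+1}]$ and $[y_k,y_{k+1}]$, so it is short. By Lemma~\ref{l:holder}, $\wt a^{(k+1)}-\wt a^{(k)}$ is short too. By \eqref{e:L} and Lemma~\ref{l:gap}, the class $\wt a^{(k)}-La^{(k)}$ is eventually constant. Evaluating $\wt\eta$ on it and letting $k\to\infty$, we find that $\pi x-\pi y-\nu(x-y)$ is a period of $\wt\eta$. Thus $\pi x-\nu x$ takes countably many values on the density points, and is constant on a set of positive length. As $\pi$ preserves measure, $\nu=\pm1$.
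\end{proof}

Reversing the orientation of $\wt M$ if necessary, we assume that the sign is $+$. We shrink $E$ and identify $\wt I$ with $I$ by a translation, so that $\pi$ is the identity. Fix a density point of $E$. By Lemma~\ref{l:bal} there are segments $J=J_k$ around it which are balanced for both flows. Let $\tau_J$ and $\wt\tau_J$ be the first return times of $\vp$ and $\wt\vp$ to $J$.

By \eqref{e:corr} and the continuity of $r$, the two orbits of a point of $E\cap J$ visit the same points of $E\cap J$ in the same order. So if $x$, $T_Jx$ and $\wt T_Jx$ all lie in $E$, then
\begin{equation}\label{e:same}
T_Jx=\wt T_Jx,\qquad\tau_J(x)-\wt\tau_J(x)=r(T_Jx)-r(x)=o(1).
\end{equation}
Such points have relative measure $1-o(1)$ in $J$.

\subsection{Matching the saddles}
Fix an incoming separatrix of $\vp$ and let $z_k$ be its last point in $J_k$. Let $\sigma$ be the prong of its saddle crossed by the orbits just to the right of $z_k$. The left side is treated in the same way.

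\begin{lemma}\label{l:match}
Suppose that this saddle is degenerate, or that $\gamma=0$. Then for large $k$ some incoming separatrix of $\wt\vp$ has its last point $\wt z_k$ in $J_k$ within $o(1/\ell)$ of $z_k$. The associated prong $\wt\sigma$ has the same order and leading coefficient as $\sigma$.

In the degenerate case $|\wt z_k-z_k|\le\ell^{-1-c}$. If $\wt z_k=z_k$ for infinitely many $k$, with the same $\wt\sigma$, then $p_{\wt\sigma,j}=p_{\sigma,j}$ for all $j$.
\end{lemma}
\begin{proof}
It is enough to argue along subsequences. Use the coordinate $w=\ell(x-z_k)$. We may assume that either a cut point for $\wt\vp$ has coordinate $\delta\to0$, or all these cut points stay away from $0$, in which case we put $\delta=0$. For a small fixed $c_1$, both return maps are translations on $|\delta|<w\le c_1$. There \eqref{e:g} gives
\begin{equation}\label{e:diff}
\tau_J-\wt\tau_J=f_\sigma\Bigl(\frac w\ell\Bigr)-f_{\wt\sigma}\Bigl(\frac{w-\delta}\ell\Bigr)+\sum_i\pm f_{\sigma_i}\Bigl(\frac{|w-w_i|}\ell\Bigr)+g_*(w),
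\end{equation}
with $g_*',g_*''=O(1)$. The second term is present only if the $\wt\vp$-orbit of that cut point runs into a saddle before returning, and we may take $\wt\sigma$ independent of $k$. The sum collects the other crossings of both flows. By \eqref{e:A}, \eqref{e:B} and the separation of the cut points, $2c_1\le|w_i|\le\ell$, and each unit interval contains $O(1)$ of the $w_i$. By \eqref{e:same}, the left side tends to zero in measure.

\emph{The case $\gamma=0$.} The right side of \eqref{e:diff} is
\[
-b_\sigma\log w+b_{\wt\sigma}\log(w-\delta)+A(w)+o(1),
\]
where $A''=O(1)$ on $[0,c_1]$, and $b_{\wt\sigma}=0$ if the second term is absent. Convergence in measure shows that $A$ is bounded at two separated points, hence on all of $[0,c_1]$. In the limit $(b_\sigma-b_{\wt\sigma})\log w$ is bounded, so $b_{\wt\sigma}=b_\sigma>0$.

\emph{The degenerate case.} Fix a large $B$. On $[c_1e^{-2B},c_1]$, all terms of \eqref{e:diff} other than the powers in \eqref{e:f} vary in total by $O(B+\sum|w_i|^{-1})=O(\log\ell)$. Replacing them by a constant, we obtain a function
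\[
G(w)=\sum_jp_{\sigma,j}\Bigl(\frac w\ell\Bigr)^{-j/m}-\sum_jp_{\wt\sigma,j}\Bigl(\frac{w-\delta}\ell\Bigr)^{-j/\wt m}+A(w)
\]
which is $O(\log\ell)$ on this interval outside a set of measure $o(1)$. Here $A$ is holomorphic and $O(\ell^2)$ on the disc $|w|\le c_1$.

For large $k$, the function $G(c_1e^\zeta)$ extends holomorphically to the half-strip $-2B\le\operatorname{Re}\zeta\le0$, $\operatorname{Im}\zeta\ge0$, where it is $O(\ell^2)$. Consider the points with $|\operatorname{Re}\zeta+B|\le1$ and $2\pi\le\operatorname{Im}\zeta\le4\pi$. Seen from them, the vertical sides have harmonic measure $O(1/B)$, and the exceptional part of the base has harmonic measure $o(1)$. By the two-constants theorem, $|G|\le\ell^{C/B}$ at these points for large $k$, with $C$ independent of $B$.

Subtract the values at heights $2\pi$ and $4\pi$. The single-valued function $A$ cancels, and on a fixed interval of positive $w$ we get
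\[
\sum_j\epsilon_{j/m}\,p_{\sigma,j}\,\ell^{j/m}w^{-j/m}-\sum_j\epsilon_{j/\wt m}\,p_{\wt\sigma,j}\,\ell^{j/\wt m}(w-\delta)^{-j/\wt m}=O(\ell^{C/B}),
\]
where $\epsilon_\alpha=e^{-4\pi i\alpha}-e^{-2\pi i\alpha}\ne0$ for $0<\alpha<1$. Choose $B$ with $C/B<1/(2m)$. Comparing the highest powers of $\ell$ shows that the second sum is present, that $\wt m=m$ and that $p_{\wt\sigma,m-2}=p_{\sigma,m-2}$. Dividing by $\ell^{1-2/m}$ then gives $\delta=O(\ell^{-1/(2m)})$. If $\delta=0$, we can compare all powers of $\ell$.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{t:inv}]
Let $x$ be as in \eqref{e:same}. By \eqref{e:L} and Lemma~\ref{l:gap}, $L$ takes its return loop in $M$ to its return loop in $\wt M$. For large $k$ such loops generate both homology groups. The intersection number of the return loops of $x$ and $y$ depends only on the order of $x,y$ and the order of their images. Hence $L$ is surjective and preserves the intersection form. It is thus a symplectic isomorphism, and so is induced by a homeomorphism. As $\wt\eta\circ L=\eta$, this proves (a).

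Part (b) holds on $E$. Both sides are constant along orbits, so it holds a.e.\ by ergodicity.

If $\gamma=0$, then $\wt\gamma=0$. Lemma~\ref{l:match} gives an injective map $z_k\mapsto\wt z_k$ between the incoming separatrices which preserves $b_\sigma=1/\lambda$. By symmetry it is bijective. Each saddle has two incoming separatrices, and (c) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:self}]
Replacing $s$ by $s^2$, we may assume $s>0$. The flow $\{\vp_{st}\}$ has the flat model $X_s$, and its functions \eqref{e:f} are $s^{-1}f_\sigma(u/s)$. So the leading coefficients of the prongs of maximal order are multiplied by $s^{\gamma-1}$. By Lemma~\ref{l:match}, applied in both directions, the largest of them is an isomorphism invariant. Hence $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
\emph{Step 1: the return maps coincide.} The points $z_k$ and $z_{k+1}$ lie on one separatrix, so $z_{k+1}-z_k=\eta(a)$ for a short class $a\in H_1(M;\Z)$. Likewise $\wt z_{k+1}-\wt z_k=\wt\eta(\wt a)$ for a short class $\wt a\in H_1(\wt M,\wt\Sigma;\Z)$. By Lemma~\ref{l:match},
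\[
\wt\eta(\wt a-La)=(\wt z_{k+1}-z_{k+1})-(\wt z_k-z_k)=O(\ell^{-1-c}).
\]
By Lemma~\ref{l:gap}, $\wt z_k-z_k$ is eventually constant, hence zero. By symmetry, for large $k$ the points of $J_k$ which run into a saddle before returning are the same for both flows.

The other discontinuities are the preimages of the endpoints. By \eqref{e:same}, the leftmost image intervals of $T_J$ and $\wt T_J$ arise from the same translation, and so do the rightmost ones. Hence these preimages agree as well. The two maps exchange the same intervals, and \eqref{e:same} gives $T_J=\wt T_J$.

Fix such a segment $J_*=J_{k_0}$ with $k_0$ large. Put $T=T_{J_*}$ and $F=\tau_{J_*}-\wt\tau_{J_*}$. Almost every $T$-orbit meets $E$, so $r$ extends to a measurable function on $J_*$ with
\[
\Phi x=\wt\vp_{r(x)}x,\qquad F=r\circ T-r\quad\text{a.e.}
\]

\emph{Step 2: the singularities of $F$ cancel.} Since $T_{J_*}=\wt T_{J_*}$, the separatrices are paired in the same way at all later scales. By the last part of Lemma~\ref{l:match}, the power terms in $F$ cancel. Thus $|F''|\le Cd^{-2}$, where $d$ is the distance to the points which run into a saddle. For large $k$, the function $\tau_{J_k}-\wt\tau_{J_k}$ is a Birkhoff sum of $F$. So the terms of \eqref{e:diff} after the first two together have a bounded second derivative. The argument given for $\gamma=0$ applies again and yields $b_{\wt\sigma}=b_\sigma$. By \eqref{e:f}, $|F''|\le Cd^{\alpha-2}$ for some $\alpha\in(0,1)$.

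Next, let $U\subset J_k$ be an interval of length at least $c/\ell$ without cut points, whose endpoints satisfy \eqref{e:same}. The increment of $\tau_{J_k}-\wt\tau_{J_k}$ over $U$ tends to zero. It equals the integral of $F'$ over the set swept out by $U$ under $T$ before the return to $J_k$. By \eqref{e:A}, these sets have measure bounded below and become equidistributed in $J_*$. As $F'\in L^1$, we get $\int F'=0$.

\emph{Step 3: continuity.} Let $J'\subset J_*$ be admissible. The function $\tau_{J'}-\wt\tau_{J'}$ is smooth inside the intervals exchanged by $T_{J'}$ and inherits both properties from Step 2. By (D3), $r$ agrees a.e.\ on $J'$ with a continuous function.

Every point of $M\setminus\Sigma$ has a neighbourhood parametrized by $(t,x)\mapsto\vp_tx$, with $x$ in the interior of $J'$. On it, $\vp_tx\mapsto\wt\vp_{t+r(x)}x$ is a continuous map equal a.e.\ to $\Phi$. These maps agree on overlaps, and the same construction applies to $\Phi^{-1}$. So $\Phi$ agrees a.e.\ with a homeomorphism $M\setminus\Sigma\to\wt M\setminus\wt\Sigma$. The saddles are the ends of these punctured surfaces, so it extends to a homeomorphism $M\to\wt M$.
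\end{proof}

We finish with an example showing that logarithmic singularities behave differently from power singularities. It concerns special flows over rotations, where the distance between two singularities plays the role of a relative period. We do not decide whether the same happens for smooth flows with non-degenerate saddles.

\begin{example}\label{ex}
Let $f_\beta(x)=2-\log|2\sin\pi(x-\beta)|-\log|2\sin\pi(x+\beta)|$. We claim that for a.e.\ $(\alpha,\beta)$ there are uncountably many $\beta'$ such that the special flows over the rotation by $\alpha$ under $f_\beta$ and $f_{\beta'}$ are isomorphic.

Write $\|\cdot\|$ for the distance to $\Z$. By Fourier expansion, $f_\beta-f_{\beta'}$ is an $L^2$ coboundary whenever
\[
D(\beta,\beta')^2=\sum_{k\ge1}\frac{|\cos2\pi k\beta-\cos2\pi k\beta'|^2}{k^2\|k\alpha\|^2}<\infty .
\]
This $D$ is a complete metric, with values in $[0,\infty]$, on the circle modulo sign. For a.e.\ $(\alpha,\beta)$ there is a sequence of denominators $q$ of $\alpha$ with $q\|q\alpha\|\to0$ and $\|q\beta\|\to0$. We have
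\[
D(\beta,\beta+q\alpha)^2\le C\sum_{k\ge1}\|k(2\beta+q\alpha)\|^2\frac{\|kq\alpha\|^2}{k^2\|k\alpha\|^2}.
\]
Fix $N$. Over any $q$ consecutive values of $k$, the sum of $\min(q^2,\|k\alpha\|^{-2})$ is $O(q^2)$. So the terms with $k\ge Nq$ contribute $O(1/N)$. The terms with $k<Nq$ and $q\nmid k$ contribute $O(Nq^2\|q\alpha\|^2)$. The remaining ones contribute $O(N(\|q\beta\|+q\|q\alpha\|)^2)$.

Hence $D(\beta,\beta+q\alpha)\to0$, and the same holds with $\beta+n\alpha$ in place of $\beta$. The $D$-closure of $\{\beta'\in\beta+\Z\alpha\colon D(\beta,\beta')<\infty\}$ is thus complete and has no isolated points, so it is uncountable.
\end{example}

\end{document}
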